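\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Herm}{\mathrm{Herm}}

\title{Compact Lie groups of large rank and framed bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Becker and Schultz conjectured that a compact connected Lie group of large rank,
with its left invariant framing, is a framed boundary. We prove this for all groups
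which do not contain a large simply connected normal subgroup $Sp(4k+3)$ or
$Spin(2k)$, $4\nmid k$. In particular the conjecture holds for all groups with
centre of odd order and for all simple groups which are not simply connected.
\end{abstract}

\tableofcontents

\section{Introduction}

The most symmetric framed manifolds are the compact connected Lie groups. If we
translate an oriented basis of the Lie algebra of such a group $G$ from the left,
then we obtain a framing, and hence a class
$$[G]\in\Omega^{fr}_{\dim G}\cong\pi_{\dim G}$$
in the stable homotopy groups of spheres. In low rank these classes are among the
best known elements of $\pi_*$. For suitable orientations we have
$$[U(1)]=\eta,\quad [Sp(1)]=\nu,\quad [SO(3)]=2\nu,\quad [SU(3)]=\bar\nu,\quad
[Sp(2)]=\beta_1,\quad [G_2]=\kappa ,$$
see \cite{Min18}. The problem of determining $[G]$ goes back to Gershenson
\cite{Ge} and Atiyah and Smith \cite{AS}. Becker and Schultz \cite{BS} conjectured
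that $[G]=0$ once the rank is large, and suggested a threshold near ten. We consider
the qualitative form of their conjecture:
\begin{equation}\label{conj}
[G]=0\quad\mbox{for all but finitely many } G .
\end{equation}

A general $G$ is a central product of a torus and simple groups. Since $[G]$ need
not be the product of the classes of these factors, (\ref{conj}) is not just a
statement about simple groups. The main result of this paper is the vanishing
Theorem \ref{main}, which allows arbitrary central products. It says that a group of
large rank with $[G]\neq0$ must contain a normal subgroup of large rank isomorphic to
one of the simply connected groups
\begin{equation}\label{residual}
Sp(n),\ \ n\equiv 3 \bmod 4,\qquad\quad Spin(n),\ \ n\equiv 2,4,6 \bmod 8 .
\end{equation}
Thus (\ref{conj}) holds without any condition on the type for groups with centre of
odd order, e.g.\ for adjoint groups, and for simple groups which are not simply
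connected. For the factors of type $D$ covered by the theorem no assumption on the
rank is needed (Proposition \ref{typeD}).

The proof uses two mechanisms, which we first describe informally. If a group $P$ acts
transitively on the unit sphere of a representation, then it is a frame bundle of
this sphere, and its central quotients are frame bundles of lens spaces. A manifold
which bounds the lens space carries a vector field with finitely many zeros. The frame
bundle over the complement of the zeros is a framed bordism, and it gives a relation
\begin{equation}\label{introeuler}
[P/C]=e\,[P],
\end{equation}
where $e$ is an Euler number. This applies to central products because the centre of
a connected group lies in a torus. We therefore only have to fill the lens space
together with a map to $\C P^\infty$, rather than a map to $BC$. The details are in
Section \ref{eulersec}.

For the second mechanism we let a small group $K=Sp(m)$ act on $G$ from both sides,
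through two large representations which differ by the standard representation $V$.
Right translations then give diffeomorphisms of the adjoint bundle over the
quotient. They change the framing by an explicit class in $KO^{-1}$, but they cannot
change the bordism class. If this change is $J$-equivalent to the one defined by $kV$,
then we obtain
\begin{equation}\label{introgauge}
\binom km[G]=0 .
\end{equation}
This is explained in Sections \ref{orbitsec} and \ref{gaugesec}. In Section
\ref{sympsec} a twisted form of (\ref{introgauge}) is used for central products with
symplectic groups. The pieces are put together in Section \ref{proofsec}.

We now recall what was known. Bunke and Naumann \cite{BN} discuss how index theory can
identify the class of an explicit framed manifold, by means of the $e$-invariant and
the $f$-invariant of Laures. These invariants see Adams--Novikov filtration one and
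two. By a theorem of Knapp \cite{Kn} the filtration of $[G]$ is at least the rank of
$G$, so they give no information from rank three on. The basic general result is the
theorem of Ossa \cite{Os},
\begin{equation}\label{ossa}
72\,[G]=0 \qquad (\dim G>0).
\end{equation}
Minami \cite{Min03} proved that
\begin{equation}\label{minami}
[Sp(n)]_{(3)}=[SO(2n+1)]_{(3)}=0\qquad\mbox{for } n\ge3,\ n\ne5,7,11 .
\end{equation}
We use (\ref{ossa}) and (\ref{minami}). The vanishing of $[SO(2n)]$ and the
$3$-primary result for $SU(n)$ are also known, see the introductions of
\cite{Min03,Min07}; we include short proofs. In \cite{Min07} it is shown that
$SO(8n+1)$, $SO(32n+3)$, $Sp(8n)$ and $SU(8n+1)$ bound. Minami has also published a
general vanishing statement for simple groups beyond the low rank examples
\cite{Min16}. Our arguments are independent of that paper.

Several of our tools are adapted from other contexts. Relation (\ref{introeuler}) is
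in the spirit of Reinhart's vector field bordism \cite{Re}. The framing $\mu$ in
Section \ref{orbitsec} is the one behind Miller's stable splitting \cite{Mil}, and the
map $\Phi_U$ is modelled on the wall crossing for moment maps of quiver
representations. Two-sided actions are familiar from \cite{GM}. Outer automorphisms
were applied to this problem in \cite{BS}, and the Adams conjecture in \cite{Os}.

We do not prove (\ref{conj}) in full, and we do not reach a threshold near ten. The
cases which we leave open are described at the end of Section \ref{proofsec}.

\section{Circle bundles and the $J$-homomorphism}\label{circlesec}

This Section fixes notation and collects some consequences of Ossa's description of
the circle transfer.

We write $\pi^*(X)$ for unreduced stable cohomotopy. For a closed framed $d$-manifold
$X$, evaluation on the fundamental class is a map $\int_X:\pi^{-i}(X)\to\pi_{d+i}$
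with $\int_X1=[X]$. An automorphism of a real vector bundle on $X$ has a class
$\xi\in KO^{-1}(X)$. If we twist the framing by $\xi$, then the bordism class becomes
$\int_XJ(\pm\xi)$, where $J:KO^{-1}(X)\to\pi^0(X)^\times$ is the $J$-homomorphism. The
sign depends on conventions and will play no role.

The circle bundle $S(L)$ of a hermitian line bundle $L\to X$ inherits a framing, and
$[S(L)]=\int_Xt(L)$ for the transfer class $t(L)\in\pi^{-1}(X)$. By
\cite[Lemmas 2.2, 2.3]{Os} we have
\begin{equation}\label{transfer}
t(L)=j(r(bL)),\qquad t(1)=\eta .
\end{equation}
Here $b$ is the Bott element, $r$ is realification, and
$j:KO^{-2}(X)\to\pi^{-1}(X)$ is, up to sign, the looped $J$-homomorphism. It is
natural and additive. If $S\subset G$ is a circle, then $X=S\backslash G$ is framed by
$TX\oplus\fs\cong X\times\fg$, and $G\to X$ is a circle bundle of this kind.

\begin{lem}\label{double}
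If $(L-1)^2=0$ in $K(X)_{(2)}$, then $[S(L)/\pm1]=2[S(L)]+\eta[X]$ at the prime $2$.
\end{lem}
\begin{proof}
We have $S(L)/\pm1=S(L^2)$ and $L^2=2L-1$. Now apply (\ref{transfer}).
\end{proof}

\begin{lem}\label{twosphere}
If the circle $S$ lies in a subgroup $K\subseteq G$ isomorphic to $Sp(1)$ or $SO(3)$,
then $[S\backslash G]=0$.
\end{lem}
\begin{proof}
The manifold $S\backslash G$ is the sphere bundle of the bundle over $K\backslash G$
associated to $\fk$. The disc bundle is parallelized by
$T(K\backslash G)\oplus\fk\cong\fg$. On the boundary this differs from the given
framing by a rotation of $\fs^\perp\subset\fk$ through a right angle, which is
$S$-equivariantly homotopic to the identity.
\end{proof}

\begin{lem}\label{so}
For $n\geq2$ we have $[SO(2n)]=0$.
\end{lem}
\begin{proof}
Let $S=SO(2)$ and $X=S\backslash SO(2n)\subset X'=S\backslash SO(2n+1)$. On $X'$ we
have $r(L-1)=0$. By the Bott exact sequence $b(L-1)$ is the complexification of a class
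$\xi\in KO^{-2}(X')$. Hence $t(L)=\eta+2j(\xi)$, and Lemma \ref{twosphere} gives
$[SO(2n)]=2\int_Xj(\xi)$.

Conjugation by the reflection in the last coordinate of $\R^{2n}$ reverses the framing
of $X$, since it has determinant $(-1)^{2n-1}$ on the Lie algebra. On $X'$ it agrees
with conjugation by an element of the connected group $SO(2n-1)$, which centralizes $S$.
It therefore fixes $\xi$, and $\int_Xj(\xi)=-\int_Xj(\xi)$.
\end{proof}

Groups with many small factors are dealt with by the nilpotence theorem.

\begin{prop}\label{bounded}
For every $a$ there are only finitely many compact connected Lie groups with
$[G]\ne0$ whose simple factors all have rank at most $a$.
\end{prop}
\begin{proof}
Let $T$ be a maximal torus and $l=\dim T$. Then
$[G]=\pm\int_{T\backslash G}t(L_1)\cdots t(L_l)$. Each factor is pulled back from a
class of odd degree on $\C P^\infty$, which vanishes in complex cobordism. So the
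Adams--Novikov filtration of $[G]$ is at least $l$, as in \cite{Kn}. By the
Hopkins--Smith form of the nilpotence theorem \cite{DHS}, the largest filtration of a
non-zero element of $\pi_d$ is $o(d)$, see \cite[3.5]{Ho} and \cite[Theorem 3.30]{Ma}.
Since $\dim G/l$ is bounded in terms of $a$, the condition $[G]\neq0$ bounds $\dim G$.
There are only finitely many compact connected Lie groups in each dimension.
\end{proof}

\section{Central products and the vanishing theorem}\label{mainsec}

Here we describe how a simple factor sits in $G$, and we state the main result.

A simple factor of $G$ is a closed connected normal subgroup $G_1$ with simple Lie
algebra. Let $\tilde G_1$ be its universal covering and let $G'$ be the identity
component of its centralizer. Then there are a central subgroup $C\subseteq\tilde G_1$
and a homomorphism $\phi$ from $C$ to the centre of $G'$ such that
\begin{equation}\label{central}
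G=(\tilde G_1\times G')/C,\qquad G_1=\tilde G_1/\ker\phi ,
\end{equation}
where $C$ is embedded by $c\mapsto(c,\phi(c))$. The image of $\phi$ lies in a maximal
torus of $G'$. So if $C$ is given as a subgroup of $U(1)$, then $\phi$ extends to a
homomorphism
\begin{equation}\label{extend}
\phi:U(1)\to G' .
\end{equation}
If a prime $p$ does not divide $|C|$, then $BC$ is stably trivial at $p$, so that the
transfer class of a $C$-covering is the constant $|C|$. In this case
\begin{equation}\label{cover}
[\tilde G_1]\,[G']=|C|\,[G]\qquad\mbox{at } p .
\end{equation}

\begin{ddd}
A simple factor is called residual if it is isomorphic, as a Lie group, to one of the
groups in (\ref{residual}).
\end{ddd}

\begin{theorem}\label{main}
There is a number $r_0$ such that $[G]=0$ for every compact connected Lie group $G$
which has a non-residual simple factor of rank at least $r_0$.
\end{theorem}

The proof will be completed in Section \ref{proofsec}. Residual factors are simply
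connected and contain an involution which is central in $G$. Together with Proposition
\ref{bounded} the theorem therefore has the following consequence.

\begin{kor}\label{cor}
In each of the following classes of compact connected Lie groups all but finitely many
members are framed boundaries:
\begin{enumerate}
\item the groups without a residual factor of rank greater than a given number,
\item the groups whose centre is finite of odd order,
\item the groups none of whose simple factors is simply connected.
\end{enumerate}
\end{kor}

\section{Frame bundles and Euler numbers}\label{eulersec}

In this Section we prove (\ref{introeuler}) and apply it to factors of type $A$ and $D$.

Let $P$ be a compact connected Lie group, and let $V$ be an orthogonal representation of
dimension $N\ge2$ such that $P$ is transitive on the unit sphere $S(V)$. A $P$-structure
on a manifold is a principal $P$-bundle together with a stable isomorphism between the
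tangent bundle and the bundle associated to $V$. Let $C\subset P$ be a finite central
subgroup which acts freely on $S(V)$. The isomorphism $TS(V)\oplus\R\cong S(V)\times V$
gives the lens space $\Lambda=S(V)/C$ a $P$-structure with principal bundle
$S(V)\times_CP$. The outer normal is a unit section of the associated vector bundle.

\begin{prop}\label{euler}
Let $B$ be a compact $N$-manifold with a $P$-structure.
\begin{enumerate}
\item If $B$ is closed and $e$ is the Euler number of $V$ on $B$, then $e[P]=0$.
\item If $\partial B=\Lambda$ and $e$ is the Euler number relative to the normal section,
then $[P/C]=e[P]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H$ be the stabilizer of $v_0\in S(V)$, so that
$V\cong\R\oplus\mathfrak p/\mathfrak h$ as a representation of $H$. A unit section of $V$
over an $N$-manifold with a $P$-structure reduces the principal bundle to an $H$-bundle
$Q$. The manifold $Q$ is framed by the stable isomorphism
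$$TQ\cong Q\times(V\oplus\mathfrak h)\cong Q\times(\R\oplus\mathfrak p).$$
Over $S(V)$ the normal section gives $\{(x,g):gv_0=x\}\cong P$. The left invariant vector
field of $\xi\in\mathfrak p$ projects to $g\xi v_0$, so the framing is the left invariant
one. In the same way we obtain $P/C$ over $\Lambda$.

Choose a section over $B$ with non-degenerate zeros which is the normal section on the
boundary, and remove small discs around the zeros. On the boundary of a disc around a
zero of index $1$ all data are homotopic to those on $S(V)$. Such a zero thus contributes
$[P]$. A zero of index $-1$ contributes $-[P]$, because a pair of zeros of opposite
index can be created in a disc on which the section has no zeros. The bundle $Q$ over the
complement of the discs is the required framed bordism.
\end{proof}

Suppose that $P=P_1\times G'$, that $G'$ acts trivially on $V=\C^n$, and that $C$ acts on
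$V$ by scalars. By (\ref{extend}) the $G'$-bundle on $\Lambda$ is induced from the line
bundle $L=S(V)\times_C\C$. For $P_1=SU(n)$, $SO(2n)$ or $Spin(2n)$ the map from $BP_1$ to
its stabilization is at least $2n$-connected. In these cases a manifold $B$ as in part 2
exists as soon as
\begin{equation}\label{fill}
[\Lambda,L]=0\quad\mbox{in}\quad\Omega^{SU}_{2n-1}(\C P^\infty),\
\Omega^{SO}_{2n-1}(\C P^\infty)\ \mbox{or}\ \Omega^{Spin}_{2n-1}(\C P^\infty),
\end{equation}
respectively.

\begin{prop}\label{typeA}
Let $\tilde G_1=SU(n)$.
\begin{enumerate}
\item If $[SU(n)]$ vanishes at a prime $p$, then so does $[G]$.
\item $[SU(n)]$ vanishes at $2$ if $8\mid n$, and at $3$ if $3\mid n$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite{CF66} we have
$\Omega^{SU}_{2n-1}(\C P^\infty)\cong\Omega^{SU}_{2n-1}\oplus\Omega^U_{2n-3}$. This group
is zero for even $n$ and is annihilated by $2$ for odd $n$. Proposition \ref{euler}, whose
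proof applies equally to two copies of $\Lambda$, shows that $[G]$ for even $n$, and
$2[G]$ for odd $n$, is a multiple of $[SU(n)][G']$. If $n$ is odd and $p=2$ we use
(\ref{cover}) instead.

By \cite{CL} the square of an oriented manifold is unoriented bordant to an $SU$-manifold
if all its Pontrjagin numbers with a factor $p_1$ are even. Applied to $\HH P^2$ this gives
a closed $SU$-manifold of dimension $16$ whose Chern number $c_8$ is odd. Its powers prove
the assertion at $2$. At $3$ we use the powers of $S^6=G_2/SU(3)$.
\end{proof}

\begin{prop}\label{typeD}
If $\tilde G_1=Spin(2n)$, $n\ge3$, and $G_1$ is not residual, then $[G]=0$.
\end{prop}
\begin{proof}
Let $\epsilon$ generate the kernel of $Spin(2n)\to SO(2n)$, and take $V=\R^{2n}$. The only
lens space which occurs is $\Lambda=\R P^{2n-1}$. Its Stiefel--Whitney classes and $c_1(L)$
have even degree. So all Stiefel--Whitney numbers and all rational characteristic numbers
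of $(\Lambda,L)$ vanish.

Assume first that $\epsilon\in\ker\phi$. Then $G$ is $P=SO(2n)\times G'$ or the quotient of
$P$ by a central involution which acts as $-1$ on $V$. Characteristic numbers detect
$\Omega^{SO}_*(\C P^\infty)$ by \cite[\S17]{CF64}, so (\ref{fill}) holds. Hence $[G]$ is a
multiple of $[P]$, which vanishes by Lemma \ref{so}.

Otherwise $n$ is even, and either $G_1$ is a half-spin group or $4\mid n$. We put
$$P=(Spin(2n)\times G')/(C\cap\langle\epsilon\rangle).$$
Then $G$ is $P$ or the quotient of $P$ by an involution $(\omega,\phi(\omega))$, where
$\omega$ is a lift of $-1\in SO(2n)$. Conjugation by a reflection fixes $\epsilon$ and induces
an orientation reversing automorphism of $P$. Thus $2[P]=0$.

If $G_1$ is a half-spin group, then we can take $\phi(\omega)=1$. Let $B$ be the disc bundle
of $\mathcal O(-2)\to\C P^{n-1}$, with the trivial $G'$-bundle. It is spin since $n$ is even,
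and $\partial B=\Lambda$. The two spin structures on $\Lambda$ correspond to $\omega$ and
$\epsilon\omega$ and are exchanged by a reflection. So $B$ or its mirror image induces the
required structure, and $[G]=\pm\chi(B)[P]=\pm n[P]=0$.

If $4\mid n$, then the closed spin manifold $(\HH P^2)^{n/4}$ gives $3^{n/4}[P]=0$, hence
$[P]=0$. Both summands of
$\Omega^{Spin}_{2n-1}(\C P^\infty)\cong\Omega^{Spin}_{2n-1}\oplus\Omega^{Spin^c}_{2n-3}$ are
detected by Stiefel--Whitney numbers, since $2n-1\equiv7\bmod 8$, see \cite{ABP} and
\cite[Ch.\ XI]{St}. So (\ref{fill}) holds for the spin structure defined by $\omega$. The
resulting structure on $B$ induces a $P$-structure, and $[G]$ is a multiple of $[P]$.
\end{proof}

\section{Free orbits and conjugation}\label{orbitsec}

In this Section we compare the action of $Sp(m)$ on itself by translation with its action by
conjugation. The comparison is the source of the binomial coefficient in (\ref{introgauge}).

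From now on we fix $p\in\{2,3\}$ and localize all homotopy, cohomotopy and $K$-groups, and all
spherical fibrations, at $p$. A trivialization of the localized tangent spherical fibration of
a closed manifold suffices to define its class and its integral, and we again call it a framing.

Let $K$ be a compact Lie group and $W$ a virtual real representation. A closed $K$-manifold $F$
with an equivariant stable isomorphism $TF\cong F\times W$ has a Pontrjagin--Thom class $\{F\}$
in the equivariant stable stem $\pi^K_W$. A proper equivariant map $\Phi:W_0\to W_1$ of
representations has a class $\{\Phi\}\in\pi^K_{W_0-W_1}$. It equals the class of the fibre over
any $K$-fixed regular value. If $\dim W=\dim K$, then the free orbit $K$ has a class
$t_W\in\pi^K_W$. It is well defined up to sign, because an equivariant framing of a free orbit
is determined by its value at one point.

Let $M$ be a closed connected free $K$-manifold with an equivariant stable isomorphism
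$TM\cong M\times D$, and put $X=M/K$. We denote representations and their associated bundles by
the same symbol. Then $TX=D-\fk$. A trivialization $\tau$ of the spherical fibration of $D-\fk+W$
over $X$ turns the fundamental class of $X$ into a stable homotopy class of the Thom spectrum
$X^W$. Evaluation on this class gives a homomorphism
$$I_\tau:\pi^K_W\to\tilde\pi^0(X^W)\to\pi_* ,\qquad I_\tau\{F\}=[M\times_KF],$$
where $M\times_KF$ is framed by $\tau$. We call $\tau$ normalized if its pull-back to $M$ is
homotopic to the tautological trivialization of an associated bundle. In this case
\begin{equation}\label{normalized}
I_\tau(t_W)=\pm[M].
\end{equation}
The principal bundle $M\to X$ extends canonically over the mapping cone $X\cup CM$. A
trivialization over this cone is normalized after multiplication by a constant unit.

Now let $K=Sp(m)$ and $V=\HH^m$. We work in the $\Z/2$-graded rings $RO(K)\oplus RSp(K)$ and
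$KO\oplus KSp$. We let $h$ be the class of the trivial quaternionic line, so that $h^2=4$ and $hV$
is the underlying real representation of $V$. We put $z=V-mh$ and write $I\subset RO(K)$ for the
augmentation ideal. The ring $RO(K)\oplus RSp(K)$ is the polynomial ring over $\Z[h]/(h^2-4)$ on
the exterior powers $\Lambda^1V,\dots,\Lambda^mV$, formed over $\C$. In particular, if $z$
vanishes on a space, then so does every class of virtual dimension zero.

\begin{lem}\label{adams}
There is a power $q_0$ of $p$, depending only on $m$, with the following property. Consider a
principal $K$-bundle over a finite connected complex $T$, and a subcomplex $T_0$ such that $T/T_0$
is a suspension. If $I^3$ vanishes in $KO(T_0)$, then every element of $q_0I$ has a trivial
spherical fibration over $T$.
\end{lem}
\begin{proof}
Products vanish in the reduced cohomology of a suspension, so $I^6$ vanishes on $T$. The group
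$I/I^6$ is finitely generated, and the rational eigenvalues of $\psi^5$ on it are positive powers
of $5$. So $I/(I^6+(\psi^5-1)I)$ is finite. Let $q_0$ be the $p$-part of its exponent and apply the
Adams conjecture \cite{Qu}.
\end{proof}

Let $U=U_1\oplus\dots\oplus U_k$ be a sum of quaternionic lines. We allow an auxiliary group
$Z=\{\pm1\}$ to act on each $U_i$, trivially or by the sign. The group $K$ acts on $V$ only.
Consider the $K\times Z$-equivariant map
\begin{align*}
\Phi_U:\End(V)\oplus\Hom(U,V)&\to\Herm(V)\oplus\Hom(U,V),\\
(g,v)&\mapsto(g^*g-vv^*,\,gv),
\end{align*}
where all homomorphisms are $\HH$-linear. If $\Phi_U(g,v)=0$, then $(g^*g)^2=g^*gvv^*=0$, so that
$(g,v)=0$. As $\Phi_U$ is homogeneous it is proper, and it defines a class
$\{\Phi_U\}\in\pi_\fk^{K\times Z}$. Let $K^c$ denote $K$ with the conjugation action, and let $\mu$
be its equivariant framing as the regular level set $\{g^*g=1\}\subset\End(V)$.

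\begin{prop}\label{flip}\mbox{}
\begin{enumerate}
\item The class $\{\Phi_U\}$ is represented by $K^c$ with the framing $\mu$ twisted by the
automorphism $v\mapsto gv$ of $\Hom(U,V)$.
\item We have $\{\Phi_U\}=\sum_S\{\Phi_{U_S}\}$, where $S$ runs over the $m$-element subsets of
$\{1,\dots,k\}$ and $U_S=\bigoplus_{i\in S}U_i$.
\item We have $\{\Phi_{\HH^k}\}=\pm\binom kmt_\fk$ in $\pi^K_\fk$. In particular $\{K^c,\mu\}=0$.
\end{enumerate}
\end{prop}
\begin{proof}
On the fibre over $(1,0)$ the endomorphism $g$ is invertible, hence $v=0$ and $g\in K$. The
derivative at $(g,0)$ is $(\dot g,\dot v)\mapsto(g^*\dot g+\dot g^*g,\,g\dot v)$. This proves part 1.

Let $\Delta$ be a real diagonal endomorphism of $U$ with distinct entries $d_i$. The map
$$\Phi_{U,\Delta}(g,v)=(g^*g-vv^*,\,gv-v\Delta)$$
is properly homotopic to $\Phi_U$, since the new term is of lower order. We consider its fibre over
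$(-1,0)$. There $v$ is surjective and $\ker v$ is $\Delta$-invariant, so $\ker v=U_{S'}$ for the
complement $S'$ of an $m$-element set $S$. The fibre is thus the disjoint union of the fibres $F_S$ of
the maps $\Phi_{U_S,\Delta}$, and $\{\Phi_U\}$ is the sum of the local contributions of the $F_S$.

Near $F_S$ we write $v=(v_S,w)$ with $w\in\Hom(U_{S'},V)$. Then
$$\Phi_{U,\Delta}(g,v)=\big(\Phi_{U_S,\Delta}(g,v_S)-(ww^*,0),\ gw-w\Delta\big).$$
On $F_S$ the isomorphism $v_S$ identifies $w\mapsto gw-w\Delta$ with the automorphism of
$\Hom(U_{S'},U_S)$ which multiplies $\Hom(U_j,U_i)$ by $d_i-d_j$. These summands have dimension four,
and $Z$ acts on them by scalars. So near $F_S$ this map is invertible and equivariantly homotopic to
the identity. We can also scale the term $ww^*$ to zero without changing the fibre. The contribution
of $F_S$ is therefore $\{\Phi_{U_S}\}$, and part 2 follows.

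For $U=\HH^m$ the value $(-1,0)$ of $\Phi_U$ is regular, and its fibre $\{g=0,\ vv^*=1\}$ is a free
orbit. Together with part 2 this gives part 3. The last assertion is the case $k=0$.
\end{proof}

As a first application we treat most of the simply connected symplectic groups.

\begin{prop}\label{sp}
For every $i\ge0$ there is $n_i$ such that $[Sp(n)]$ vanishes at $2$ whenever $n\ge n_i$ and $n+1$ is
an odd multiple of $2^i$.
\end{prop}
\begin{proof}
Choose $k=2^a-1>n$, so that $\binom kn$ is odd and $n-k$ is an odd multiple of $2^i$. We apply
Proposition \ref{flip} to the group $Sp(n)$ and forget the equivariance. The framed manifold
$M=\Phi_{\HH^k}^{-1}(1,0)\cong Sp(n)$ then represents an odd multiple of $[Sp(n)]$. The map
$\Phi_{\HH^k}$ is also equivariant for a second action of $Sp(n)$, namely $(g,v)\mapsto(xg,v)$ on the
source and $(A,w)\mapsto(A,xw)$ on the target. So $M$ is equivariantly framed for left translations,
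and up to trivial summands $D$ is $n-k$ times the real standard representation.

Put $m=2^i$ and choose an odd $j$ with $0<j<2q_0$ and $j(n-k)\equiv m\bmod q_0$. For $n\ge2q_0m$ we let
$K=Sp(m)$ act on $M$ through the sum of $jV$ and a trivial representation. On $X$ we have $jz=0$, hence
$z=0$. Therefore $z^2=0$ on $X\cup CM$. Since $\fk+\Herm(V)=V^2$, the virtual representation
$$W=\Hom(\HH^m,V)-\Herm(V)$$
equals $\fk-z^2-mhz$. Up to trivial summands we get
$$D-\fk+W=(j(n-k)-m)hz-z^2 .$$
By Lemma \ref{adams} there is a normalized trivialization $\tau$, so that $[M]=\pm I_\tau(t_W)$. But
$\pm t_W$ is the class of the proper map $v\mapsto vv^*$ from $\Hom(\HH^m,V)$ to $\Herm(V)$, as the fibre
over $1$ shows. The fibre over $-1$ is empty, so $t_W=0$.
\end{proof}

\section{The relation between $[G]$ and the adjoint representation}\label{gaugesec}

We now prove (\ref{introgauge}) and work out its consequences for the classical groups.

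Let $K=Sp(m)$, and let $A_l,A_r:K\to G$ be homomorphisms such that the action
$g\mapsto A_l(x)gA_r(x)^{-1}$ on $M=G$ is free. The left invariant framing is equivariant with
$D=\Ad\circ A_r$. Let $X$ be the quotient, and let
$$\pi:Y=G\times_KK^c\to X$$
be the adjoint bundle. For a representation $A$ of $K$ the associated bundle on $Y$ has a tautological
automorphism. We denote its class in $KO^{-1}(Y)$ or $KSp^{-1}(Y)$ by $\beta(A)$. Equivalently,
$A+\beta(A)$ is the class associated to $A$ and to the principal bundle on $Y\times S^1$ with
tautological monodromy. It follows that $\beta$ is a derivation, and that it commutes with the Adams
operations on $KO^{-1}(Y)=\widetilde{KO}(\Sigma Y_+)$.

Consider a smooth map $\gamma:K^c\to G$ with $\gamma(xyx^{-1})=A_r(x)\gamma(y)A_r(x)^{-1}$. It defines
a diffeomorphism
$$\Gamma:Y\to Y,\qquad[g,y]\mapsto[g\gamma(y),y],$$
and an automorphism of $D$ over $Y$ with class $[\Ad\gamma]\in KO^{-1}(Y)$. Let
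$$T=X\cup(Y\times[0,1])\cup CG ,$$
where the ends of the cylinder are attached by $\pi$ and $\pi\circ\Gamma$. Since $\Gamma$ is induced by
an equivariant map of $G\times K^c$, the principal $K$-bundle on $X$ extends to $T$. The quotient $T/X$
is a suspension.

If $G=\tilde G/Z$ for a central subgroup $Z$ of order two, then $X$ is also the quotient of $\tilde G$ by
a free action of $K\times Z$. In this case the next statement allows $Z$ to act non-trivially on $U$.

\begin{prop}\label{gauge}
Let $\tau$ be a trivialization of the spherical fibration of $D$ over $T$. If
$J[\Ad\gamma]=J(U\beta(V))$, then $I_\tau\{\Phi_U\}=0$. In particular, if
$J[\Ad\gamma]=J(k\beta(hV))$ for some $k\geq0$, then $\binom km[G]=0$.
\end{prop}
\begin{proof}
The left invariant framing and $\mu$ give a stable isomorphism $TY\cong D$. Together with $\pi^*\tau$ it
frames $Y$, and $[Y]=I_\tau\{K^c,\mu\}=0$. With respect to $TG\cong G\times\fg$, the derivative of
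$(g,y)\mapsto(g\gamma(y),y)$ is triangular with diagonal entries $\Ad\gamma(y)^{-1}$ and $1$. The
restriction of $\tau$ to the cylinder is a homotopy between $\pi^*\tau$ and $\Gamma^*\pi^*\tau$. So
$\Gamma$ pulls the framing of $Y$ back to its twist by $-[\Ad\gamma]$, and $\Gamma^{-1}$ gives the
opposite twist. Hence $\int_YJ(\pm[\Ad\gamma])=[Y]=0$ for both signs. By part 1 of Proposition
\ref{flip} one of these integrals is $I_\tau\{\Phi_U\}$. The last assertion follows from part 3 of that
proposition and (\ref{normalized}).
\end{proof}

We always choose the action in the following way. The group $G$ has a classical factor, and we fix a
real, complex or quaternionic representation $A_0$ of $K$ according to its type. We put $q=4q_0$ and
\begin{equation}\label{action}
A_r=qA_0\oplus\mbox{trivial},\qquad A_l=qA_0\oplus V\oplus\mbox{trivial},
\end{equation}
lifted to the spin group in the orthogonal case. This is possible once the rank of the factor exceeds a
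bound which depends only on $m$ and $A_0$. The adjoint representation is a quadratic functor of the
standard representation. Therefore $D-\dim D=qD_1+\binom q2D_2$ with $D_1,D_2\in I$, and this lies in
$q_0I$. By Lemma \ref{adams} a trivialization $\tau$ exists whenever $I^3$ vanishes on $X$.

If the standard representation of the factor extends to $G$, then the action is free, since $A_l(x)$ and
$A_r(x)$ have different traces for $x\ne1$. In this case the bundles $A_l$ and $A_r$ are isomorphic on
$X$, so that $V$ is stably trivial over the field in question.

For a summand $A$ of $A_0$ we let $\gamma_A(y)$ act by $A(y)$ on one copy of $A$ in $A_r$, and by the
identity on its complement. We take products of integral powers of these maps for $\gamma$. The class
$[\Ad\gamma]$ is additive under such products.

\begin{prop}\label{su}
For large $n$ the class $[SU(n)]$ vanishes at $2$ if $8\nmid n$, and at $3$ if $3\nmid n$.
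\end{prop}
\begin{proof}
Let $m\in\{1,2,4\}$ be the $p$-part of $n$, and let $A_0=V_\C$ be the complex representation underlying
$V$. It is stably trivial on $X$. So $I$ maps into the kernel of complexification, which consists of
multiples of $\eta$. As $\eta^3=0$ in $KO$-theory, $I^3$ vanishes on $X$. We also have
$2V=V_\C\otimes_\C\HH=2mh$ on $X$. Using $\mathfrak u(V_\C)\cong V^2$ we get
$$[\Ad\gamma_{A_0}]=\beta(V^2)+(n-2m)\beta(hV)=2V\beta(V)+(n-2m)\beta(hV)=n\beta(hV).$$
Hence $\binom nm[SU(n)]=0$, and this coefficient is prime to $p$.
\end{proof}

\begin{prop}\label{typeB}
If $\tilde G_1=Spin(N)$ with $N$ odd and large, then $[G]$ vanishes at $2$.
\end{prop}
\begin{proof}
The vector representation extends to $G$. We take $m=1$ and $A_0=hV\oplus\fk$. The ring $RO(K)$ is
generated by $hV$ and its real exterior square $\fk+3$, so $I$ vanishes on $X$. For a real summand $A$ we
have $[\Ad\gamma_A]=\beta(\Lambda^2_\R A)+(N-\dim A)\beta(A)$. Thus
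$$[\Ad\gamma_{hV}]=\beta(\fk)+(N-4)\beta(hV),\qquad[\Ad\gamma_\fk]=(N-2)\beta(\fk).$$
With $\gamma=\gamma_{hV}^{N-2}\gamma_\fk^{-1}$ we obtain $(N-2)(N-4)[G]=0$.
\end{proof}

The third application is uniform in the $2$-adic valuation of $n+1$, unlike Proposition \ref{sp}.

\begin{prop}\label{two}
For large odd $n$ we have $2[Sp(n)]=0$ at $2$.
\end{prop}
\begin{proof}
We take $m=4$ and $A_0=V\oplus h\Lambda^2V$. On $X$ we have $z=0$. Let $\tilde I$ be the ideal of classes
of virtual dimension zero in $RO(K)\oplus RSp(K)$. Then $\beta$ vanishes on $\tilde I^2$, and its
restriction to $I$ factors through the real part $\mathcal N$ of $\tilde I/\tilde I^2$. This group is free
on $hz,\lambda^2z,h\lambda^3z,\lambda^4z$. It therefore embeds into the corresponding quotient for the
complex representation ring, and we calculate there.

Let $\delta_a$ be the class of $\psi^aV_\C-8$. By Newton's formula the following elements belong to
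$\mathcal N$:
$$\rho=hz=2\delta_1,\qquad s=-\lambda^2z=\delta_2/2,\qquad u=-\lambda^4z=\delta_4/4 .$$
Let $x_i^{\pm1}$ be the weights of $V_\C$. The sixth power sum of the four variables $x_i+x_i^{-1}-2$ is a
polynomial without linear term in their elementary symmetric functions. Expanding it gives
$$-792\delta_1+495\delta_2-220\delta_3+66\delta_4-12\delta_5+\delta_6=0 .$$
We divide by $-2$ and obtain the following identity in $\mathcal N$:
\begin{equation}\label{relation}
198\rho+55\psi^3\rho+3\psi^5\rho-495s-\psi^3s-132u=0 .
\end{equation}

For a quaternionic summand $A$ we have $[\Ad\gamma_A]=\beta\big(S^2A+(n-\dim_\HH A)hA\big)$. If $\alpha$
is the reduced complex class of $A$, then the argument of $\beta$ has the reduced class
$2n\alpha+\psi^2\alpha/2$. For $A=V$ this is $n\rho+s$. For $A=h\Lambda^2V$ we have
$\alpha=16\delta_1-\delta_2$, and we get $16(n\rho+s)-(4ns+2u)$.

Modulo these two elements and the images of $\psi^3-1$ and $\psi^5-1$ we thus have $s\equiv-n\rho$ and
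$2u\equiv4n^2\rho$. Relation (\ref{relation}) becomes
$$0\equiv256\rho-496s-132u\equiv8(32+62n-33n^2)\rho .$$
Put $k=8\,|32+62n-33n^2|$. By the Adams conjecture on $\Sigma Y_+$ there is a $\gamma$ with
$J[\Ad\gamma]=J(k\beta(hV))$. Hence $\binom k4[Sp(n)]=0$. As $n$ is odd, $k$ is an odd multiple of $8$,
and $\binom k4\equiv2\bmod4$.
\end{proof}

\section{Analysis of the symplectic factors}\label{sympsec}

In this Section $p=2$, $\tilde G=Sp(n)\times G'$ and $G=\tilde G/Z$, where $Z$ is generated by
$(-1,\zeta)$. We choose $\phi:U(1)\to G'$ with $\phi(-1)=\zeta$ as in (\ref{extend}). The standard
representation does not extend to $G$, so we relate $[G]$ to $[\tilde G]$ by means of a circle action.

\begin{prop}\label{spodd}
Let $n$ be odd. If $\zeta=1$ or $n\equiv1\bmod4$, then $[G]=2[Sp(n)][G']$.
\end{prop}
\begin{proof}
Let $S\subset\tilde G$ be the circle of elements $(e^{i\theta},\phi(e^{i\theta}))$, where the first entry is
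a scalar matrix. It contains $Z$. On $X_S=S\backslash\tilde G$ the standard representation gives
$n(L+L^{-1}-2)=0$, hence $(L-1)^2=0$. By Lemma \ref{double}
\begin{equation}\label{etaterm}
[G]=2[Sp(n)][G']+\eta[X_S].
\end{equation}
If $\zeta=1$, then we choose $\phi$ trivial, and $[X_S]=0$ by Lemma \ref{twosphere}.

In the other case consider the diffeomorphisms
$$[g,g']\mapsto[ge^{i\theta},\phi(e^{i\theta})g'],\qquad 0\le\theta\le\pi ,$$
of $X_S$. They form a closed loop. In the framing $TX_S\oplus\fs\cong X_S\times\fg$ their derivative is
$\Ad(e^{-i\theta})$. This loop of matrices consists of $n(n+1)/2$ full plane rotations, an odd number. The
resulting diffeomorphism of $\R/\pi\Z\times X_S$ therefore exchanges the product framings given by the
two framings of the circle. Hence $\eta[X_S]=0$.
\end{proof}

For even $n$ the circle just used only gives $n(L-1)^2=0$. We use Proposition \ref{gauge} in order to
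replace $Z$ by an involution which lies in a better circle.

\begin{prop}\label{speven}
For large even $n$ we have $[G]=0$.
\end{prop}
\begin{proof}
We take $m=1$ and $A_0=V$ in (\ref{action}). For $n>2q+2$ the traces of $A_l(x)$ and $A_r(x)$ are positive,
and they differ for $x\neq1$. So $K\times Z$ acts freely on $\tilde G$. Let $\ell$ be the real line bundle
on $X$ given by the sign character of $Z$. On $X$ we have
$$A_l=nh+(q+1)z,\qquad A_r=nh+qz,\qquad A_l\cong\ell A_r .$$
The squares of $A_l$ and $A_r$ agree, and so do their symmetric squares. Since $S^2z=z^2+hz$, this gives
$$2n\,hz+(2q+1)z^2=0,\qquad(n+1)hz+(q+1)z^2=0 .$$
The determinant of this system is odd. So $hz=z^2=0$, and $I$ vanishes on $X$. Moreover $4z=h\cdot hz=0$,
so that $A_r=nh$. As $S^2V=V^2-1$ we obtain
$$[\Ad\gamma_V]=2V\beta(V)+(A_r-V)\beta(V)=(A_l+h)\beta(V)=(h+n\ell h)\beta(V).$$
We apply Proposition \ref{gauge} with $U=h+n\ell h$, and then part 2 of Proposition \ref{flip}. For every
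trivialization $\tau$ of $D$ over $T$ this gives
$$I_\tau\{\Phi_h\}+nI_\tau\{\Phi_{\ell h}\}=0 .$$
The class $\{\Phi_h\}$ is the pull-back of $\pm t_\fk$ along the projection $K\times Z\to K$. The class
$\{\Phi_{\ell h}\}$ is its pull-back along the multiplication $K\times\{\pm1\}\to K$, whose kernel is
generated by $\sigma=(-1,-1)$. For normalized $\tau$ we conclude that
\begin{equation}\label{sigma}
[G]=\pm n\,[\tilde G/\sigma].
\end{equation}
Here the tangent bundle of $\tilde G/\sigma$ is identified with $D$ by the left invariant framing, and is
trivialized by $\tau$.

The involution $\sigma$ is the element $-1$ of the circle $S$ which acts on $\tilde G$ by
$$(g,g')\mapsto\big(\mathrm{diag}(1_{q+1},e^{i\theta}1_{n-q-1})\,g\,A_r(e^{i\theta})^{-1},\
\phi(e^{i\theta})g'\big).$$
For $e^{i\theta}\ne1$ the two matrices have fixed spaces of dimensions $q+1$ and $n-q$. These differ, so the
action is free. Let $X_S$ be the quotient, with the principal $K$-bundle induced by $S=U(1)\subset K$. On
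$X_S$ the standard representation gives $(n-2q-1)z=0$. Hence $z=0$ and $(L-1)^2=0$ on $X_S$.

We enlarge $T$ to
$$T'=T\cup(\tilde G/\sigma\times[0,1])\cup X_S ,$$
where the ends of the new cylinder are attached by the projections to $X$ and $X_S$. The principal
$K$-bundles agree over $\tilde G/\sigma$, because $\sigma$ maps to $-1\in K$ in both cases. The quotient
$T'/(X\sqcup X_S)$ is a suspension, and $I$ vanishes on $X\sqcup X_S$. By Lemma \ref{adams} we can choose a
normalized $\tau$ which extends over $T'$.

Since $TX_S\oplus\fs\cong D$, this frames $X_S$. The induced framing of $S(L^2)=\tilde G/\sigma$ is the one
in (\ref{sigma}). The induced framing of $S(L)=\tilde G$ is the left invariant one, because $\tau$ is
normalized and $\tilde G\to X$ factors through $G$. Lemma \ref{double} now gives
$$[G]=\pm n\big(2[Sp(n)][G']+\eta[X_S]\big).$$
We have $n\eta=0$, and $[Sp(n)]=0$ by Proposition \ref{sp} with $i=0$.
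\end{proof}

\section{Proof of the vanishing theorem}\label{proofsec}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{ossa}) it suffices to show that $[G]$ vanishes at $2$ and at $3$. We take $r_0>8$, so that the given
factor $G_1$ is classical, and we use the notation of (\ref{central}). The rank bounds in the preceding
sections do not depend on $G'$, $C$ or $\phi$, and only finitely many of them are used below.

For type $A$, Propositions \ref{typeA} and \ref{su} show that $[SU(n)]$, and then $[G]$, vanishes at both
primes. Type $D$ is Proposition \ref{typeD}.

For the types $B$ and $C$ the group $C$ has order at most two. The vanishing at $3$ follows from
(\ref{minami}) and (\ref{cover}), where (\ref{cover}) is also used to pass from $SO(2n+1)$ to $Spin(2n+1)$.
For type $B$ the vanishing at $2$ is Proposition \ref{typeB}.

It remains to consider $\tilde G_1=Sp(n)$ at the prime $2$. If $C$ is trivial, then $[G]=[Sp(n)][G']$ and
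$n\not\equiv3\bmod4$. Proposition \ref{sp} applies with $i=0$ or $i=1$. Now let $C=\{\pm1\}$. If $n$ is even,
we use Proposition \ref{speven}. If $n$ is odd, then $\zeta=1$ or $n\equiv1\bmod4$, because $G_1$ is not
residual. Propositions \ref{spodd} and \ref{two} give $[G]=2[Sp(n)][G']=0$.
\end{proof}

Let us finally indicate where the argument stops. Proposition \ref{sp} covers many of the residual groups
$Sp(n)$, but $n_i$ grows too fast to reach $n=2^i-1$. For these groups Proposition \ref{two} leaves a class of
order at most two, since $\binom84$ is even. If a factor $Sp(n)$ with $n\equiv3\bmod4$ is glued to $G'$ along
its centre, then we do not know whether the term $\eta[X_S]$ in (\ref{etaterm}) vanishes. For the residual spin
groups the argument of Proposition \ref{typeD} fails, because a closed spin manifold has even Euler
characteristic unless its dimension is divisible by eight. By Corollary \ref{cor}, any infinite family of
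counterexamples to (\ref{conj}) must contain residual factors of unbounded rank.

\begin{thebibliography}{Min18}

\bibitem[ABP67]{ABP}
D.~W. Anderson, E.~H. Brown, and F.~P. Peterson.
\newblock The structure of the Spin cobordism ring.
\newblock {\em Ann. of Math. (2)}, 86:271--298, 1967.

\bibitem[AS74]{AS}
M.~F. Atiyah and L.~Smith.
\newblock Compact Lie groups and the stable homotopy of spheres.
\newblock {\em Topology}, 13:135--142, 1974.

\bibitem[BS78]{BS}
J.~C. Becker and R.~E. Schultz.
\newblock Fixed point indices and left invariant framings.
\newblock In {\em Geometric Applications of Homotopy Theory I}, Lecture Notes in Math. 657, pages 1--31.
Springer, 1978.

\bibitem[BN10]{BN}
U.~Bunke and N.~Naumann.
\newblock The $f$-invariant and index theory.
\newblock {\em Manuscripta Math.}, 132:365--397, 2010.

\bibitem[CF64]{CF64}
P.~E. Conner and E.~E. Floyd.
\newblock {\em Differentiable periodic maps}.
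\newblock Springer, 1964.

\bibitem[CF66]{CF66}
P.~E. Conner and E.~E. Floyd.
\newblock Torsion in $SU$-bordism.
\newblock {\em Mem. Amer. Math. Soc.}, 60, 1966.

\bibitem[CL67]{CL}
P.~E. Conner and P.~S. Landweber.
\newblock The bordism class of an $SU$-manifold.
\newblock {\em Topology}, 6:415--421, 1967.

\bibitem[DHS88]{DHS}
E.~S. Devinatz, M.~J. Hopkins, and J.~H. Smith.
\newblock Nilpotence and stable homotopy theory I.
\newblock {\em Ann. of Math. (2)}, 128:207--241, 1988.

\bibitem[Ger74]{Ge}
H.~H. Gershenson.
\newblock A problem in compact Lie groups and framed cobordism.
\newblock {\em Pacific J. Math.}, 51(1), 1974.

\bibitem[GM74]{GM}
D.~Gromoll and W.~Meyer.
\newblock An exotic sphere with nonnegative sectional curvature.
\newblock {\em Ann. of Math. (2)}, 100:401--406, 1974.

\bibitem[Hop02]{Ho}
M.~J. Hopkins.
\newblock Algebraic topology and modular forms.
\newblock In {\em Proceedings of the ICM, Beijing 2002}, Vol.~I. arXiv:math/0212397.

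\bibitem[Kna78]{Kn}
K.~Knapp.
\newblock Rank and Adams filtration of a Lie group.
\newblock {\em Topology}, 17:41--52, 1978.

\bibitem[Mat17]{Ma}
A.~Mathew.
\newblock Examples of descent up to nilpotence.
\newblock arXiv:1701.01528.

\bibitem[Mil85]{Mil}
H.~Miller.
\newblock Stable splittings of Stiefel manifolds.
\newblock {\em Topology}, 24:411--419, 1985.

\bibitem[Min03]{Min03}
H.~Minami.
\newblock On framed cobordism classes of classical Lie groups.
\newblock {\em J. Math. Soc. Japan}, 55:1033--1052, 2003.

\bibitem[Min07]{Min07}
H.~Minami.
\newblock Remarks on framed bordism classes of classical Lie groups.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 43:461--470, 2007.

\bibitem[Min16]{Min16}
H.~Minami.
\newblock On framed simple Lie groups.
\newblock {\em J. Math. Soc. Japan}, 68:1219--1229, 2016.

\bibitem[Min18]{Min18}
H.~Minami.
\newblock An alternative proof of some results on the framed bordism classes of low rank simple Lie groups.
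\newblock {\em Math. J. Okayama Univ.}, 60:165--173, 2018.

\bibitem[Oss82]{Os}
E.~Ossa.
\newblock Lie groups as framed manifolds.
\newblock {\em Topology}, 21:315--323, 1982.

\bibitem[Qui71]{Qu}
D.~Quillen.
\newblock The Adams conjecture.
\newblock {\em Topology}, 10:67--80, 1971.

\bibitem[Rei63]{Re}
B.~L. Reinhart.
\newblock Cobordism and the Euler number.
\newblock {\em Topology}, 2:173--177, 1963.

\bibitem[Sto68]{St}
R.~E. Stong.
\newblock {\em Notes on cobordism theory}.
\newblock Princeton University Press, 1968.

\end{thebibliography}
\end{document}
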